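# Planar Graph Homomorphisms with Mixed Signs

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the planar graph homomorphism problem $\text{Pl-GH}(M)$ for every real symmetric matrix $M$, with no restriction on order, rank or signs. We prove that it is #P-hard unless each component of $M$ splits into a rank-one factor, Boolean Ising factors, and a *flat* Hadamard core. In the remaining case the problem lies in $\mathrm{FP}^{\mathrm{LWPP}}$, so it is not #P-hard unless the counting hierarchy collapses.

We obtain an explicit dichotomy between polynomial time and #P-hardness for several classes. They include all positive semidefinite matrices, all matrices of rank at most 11, all circulants of odd order, and all tensor products of real $2\times2$ matrices. Finally, we show that the universality of the FKT algorithm, in the form known for nonnegative matrices, fails for real ones.

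## 1 Introduction

A symmetric matrix $M\in\mathbb R^{q\times q}$ describes a graph on $[q]$ with weighted edges. The weighted number of homomorphisms into it from a multigraph $G=(V,E)$ is
$$Z_M(G)=\sum_{\phi:V\to[q]}\ \prod_{uv\in E}M_{\phi(u)\phi(v)}.$$
We write $\mathrm{GH}(M)$ for the problem of computing $Z_M$, and $\text{Pl-GH}(M)$ for its restriction to planar inputs. The complexity of $\mathrm{GH}(M)$ is known for nonnegative [BG], real [GGJT] and complex [CCL] matrices.

On planar inputs, the FKT algorithm [Kas] and holographic transformations [Val] solve further problems. They account for all the extra tractable cases of Boolean #CSP [CF], though not of Holant problems [CFGW].

For $\text{Pl-GH}$, Cai and Maran classified real matrices of order 3 [CM23] and nonnegative full-rank matrices of order 4 [CM24]. Cai, Maran and Young [CMY] treated nonnegative matrices whose diagonal entries can be separated by gadgets. Cai, Maran and Tang [CMT] used spectral methods to handle entrywise positive, positive definite circulants of prime order, and tensor products of nonnegative $2\times2$ matrices.

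The whole nonnegative case was then settled by Liu and Meng [LM] and by Cai and Tang [CT]. There, every tractable matrix is built by direct sums and tensor products from Ising matrices and matrices that are tractable on all graphs. For mixed signs we know of no classification beyond $q=3$.

**Results.** Our main result (Theorem 7) covers all real symmetric matrices. It gives a structural condition whose failure implies #P-hardness. When the condition holds, the problem lies in a class that is low for PP. Thus, unless the counting hierarchy collapses, it determines exactly which problems $\text{Pl-GH}(M)$ are #P-hard.

Our second result (Theorem 24) replaces this upper bound by polynomial time for a large class of matrices. The class contains the nonnegative matrices. It also contains the circulants and tensor products of [CMT], with the sign and definiteness hypotheses removed.

Our third result (Theorem 26) is a $48\times48$ matrix with entries $0,\pm1$ that is #P-hard on general graphs and tractable on planar graphs, but is not built from the two kinds of pieces above.

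We do not prove a polynomial-time algorithm for every flat core. By Theorem 7, this is the only step missing from a dichotomy between FP and #P-hardness for all real matrices. We also do not know whether flatness is decidable; compare [Und].

**Approach.** The nonnegative dichotomy is our source of hardness, and we apply it to the absolute values of gadgets. It yields the tensor decomposition except in one configuration, where we construct a crossover. For a core that is not flat, we triple one strand of a gadget and show that the result can serve as a crossover. For a flat core, we show that the partition function has only bounded prime factors.

Several tools are borrowed. The removal of proportional rows, and Hadamard matrices with weights at odd-degree vertices, come from [GGJT]. The linear space of entrywise logarithms comes from [CT]. The Wheatstone gadget is used in [LM], and the Nomura algebra is from [JMN].

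## 2 Preliminaries

Graphs may have loops and parallel edges. Real numbers are handled in a fixed finitely generated field, as in [CMT, Appendix B]. Reductions are polynomial-time Turing reductions.

The operations $A\circ B$, $A^{\circ t}$ and $|A|$ are entrywise, and zero entries stay zero under $A^{\circ t}$. We write $J$ for the all-ones matrix, $\langle A,B\rangle=\sum A_{ij}B_{ij}$, and $[\,\cdot\,]$ for an indicator. A *block* $X\times Y$ of a matrix is a nontrivial connected component of the bipartite graph of its nonzero entries. For $x,y\in\mathbb F_2^d$ put
$$K_\rho(x,y)=\prod_{r:\,x_r\ne y_r}\rho_r .$$
A *product kernel* is a matrix of the form $c\bigotimes_r\left(\begin{smallmatrix}a_r&b_r\\b_r&a_r\end{smallmatrix}\right)$.

### 2.1 Thickening and Stretching Gadgets

A *network* is a plane graph with matrices on its oriented edges and vectors on some of its vertices. A *gadget* is a network with terminals on the outer face, and an *edge gadget* has two terminals. Its *signature* is its partition function as a function of the terminal values.

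**Lemma 1.** Suppose that gadgets over a finite set $\mathcal F$, constructible in time $\mathrm{poly}(k)$, have signatures $\sum_j\lambda_j^kE_j$ for $k\geq 1$, where $\lambda_1>\lambda_2>\dots>0$. Then networks that also use $E_1$, or $\sum_j\lambda_j^tE_j$ for a fixed real $t$, reduce to networks over $\mathcal F$.

*Proof.* Put the $k$-th gadget in the $n$ marked places. The value is $\sum_\lambda c_\lambda\lambda^k$, where $\lambda$ runs over the polynomially many products of $n$ of the $\lambda_j$. A Vandermonde system gives the $c_\lambda$. The required values are $c_{\lambda_1^n}$ and $\sum_\lambda c_\lambda\lambda^t$. ∎

A matrix or vector is *available* if it arises from $M$ by finitely many uses of gadgets, scaling and Lemma 1. Networks over any finite set of available functions reduce to $\text{Pl-GH}(M)$.

If $A$ is available, parallel edges give $|A|^{\circ t}$ and $\operatorname{sgn}(A)\circ|A|^{\circ t}$. They also give the *top part* of $A$, which keeps only the entries of largest absolute value. The same holds for vectors. If $A$ is positive semidefinite, paths give $A^t$, with zero eigenvalues staying zero.

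**Lemma 2** (cf. [CCL, LM]). Evaluating networks over $\mathcal F$ with the value of one vertex fixed reduces to evaluating networks over $\mathcal F$.

*Proof.* The signatures $f_G$ of rooted networks include $\mathbf 1$. They are closed under entrywise products, by gluing roots. So they span the functions that are constant on the classes of some partition. Write the indicator of the class $X$ of $i$ as $\sum c_kf_{G_k}$. Gluing $G$ to the fixed networks $G_k$ then computes $|X|f_G(i)$. ∎

We may therefore treat each connected component of $M$ separately. Let $M\neq[0]$ be connected.

- If $M=\left(\begin{smallmatrix}0&B\\B^{\mathsf T}&0\end{smallmatrix}\right)$ is bipartite, its *sides* $R,C$ index the rows and columns of $B$. By Lemma 2 we may prescribe the side of every vertex.
- Otherwise put $B=M$ and $R=C=[q]$.

In both cases $R\times C$ is a single block of $B$.

### 2.2 Hardness Source

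**Theorem 3** ([LM, Theorem 1.1 and its extension to real entries]; see also [CT]). Let $A$ be symmetric and nonnegative. Then $\text{Pl-GH}(A)$ is #P-hard unless every component of $A$ is, after relabeling,
$$[0],\qquad uu^{\mathsf T}\otimes K_\rho,\qquad\text{or}\qquad\begin{pmatrix}0&uv^{\mathsf T}\\vu^{\mathsf T}&0\end{pmatrix}\otimes K_\rho ,$$
with $u,v,\rho$ positive.

We may take all $\rho_r\ne1$, by absorbing the other factors into $u$ and $v$. A *crossover* is the function $[x_1=x_3][x_2=x_4]$ of four terminals in cyclic order.

**Lemma 4.** If $d\ge1$ and $0<\rho_r<1$, evaluating networks of edges $K_\rho$ and crossovers is #P-hard.

*Proof.* Crossovers let us compute $Z_{K_\rho}$ on all graphs. Given $G$, join a new vertex to each $v$ by $\deg v$ edges. The value is $2^dZ_A(G)$, where $A_{xy}=K_\rho(0,x)K_\rho(x,y)K_\rho(0,y)$. This matrix is positive and invertible, with nonconstant diagonal. Theorem 3 shows that it is hard. ∎

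### 2.3 Cores and the Main Theorem

A *Hadamard matrix* is a matrix $H\in\{\pm1\}^{h\times h}$ with $HH^{\mathsf T}=hI$. We allow $h=1$.

**Definition 5.** A *symmetric core* $(H,o)$ is a symmetric Hadamard matrix with a weight $o_a\in\{0,\pm1\}$ on each index. A *bipartite core* is any Hadamard matrix with such a weight on each row and each column; its inputs are bipartite graphs with prescribed sides. Put
$$Z_{H,o}(G)=\sum_\phi\prod_{uv\in E}H_{\phi(u)\phi(v)}\prod_{\deg v\text{ odd}}o_{\phi(v)} .$$
Signatures are defined in the same way, with no weights on the terminals. The core is *flat* if, for each planar edge gadget, all nonzero entries of the signature have the same absolute value.

**Definition 6.** A *product form* of a connected $M\ne[0]$ consists of nonzero reals $\nu_i$, labels $(x_i,a_i)\in\mathbb F_2^d\times[h]$, and a core $(H,o)$ that is bipartite exactly when $M$ is. They must satisfy three conditions.

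1. For $i\in R$ and $j\in C$,
$$B_{ij}=\nu_i\nu_j\,H_{a_ia_j}\prod_{r=1}^dT_r(x_{i,r},x_{j,r}),\qquad T_r=\begin{pmatrix}1&\sigma_r\\\sigma_r&\tau_r\end{pmatrix},\quad\sigma_r>0,\ \tau_r=\pm1 .$$
2. On each side there are reals $w_0,w_1,\dots$ and a character $\chi$ of $\mathbb F_2^d$ such that, for all $(x,a)$,
$$\sum_{i:\,(x_i,a_i)=(x,a)}\nu_i^k=\begin{cases}w_k&k\text{ even},\\w_k\,\chi(x)\,o_a&k\text{ odd}.\end{cases}$$
3. If some $\tau_r=-1$, then $o=0$.

A language $L$ is in LWPP if there are $g\in\mathrm{GapP}$ and a nowhere zero $f\in\mathrm{FP}$ with $g(z)=f(0^{|z|})\,[z\in L]$. Every such $L$ satisfies $\mathrm{PP}^L=\mathrm{PP}$ [FFK].

**Theorem 7.** Let $M$ be any real symmetric matrix.

(a) If some nonzero component of $M$ has no product form with a flat core, then $\text{Pl-GH}(M)$ is #P-hard.

(b) Otherwise $\text{Pl-GH}(M)$ reduces to evaluating these cores on planar graphs, and it lies in $\mathrm{FP}^{\mathrm{LWPP}}$. In particular, it is not #P-hard unless $\mathrm{PP}^{\mathrm{PP}}=\mathrm{PP}$.

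## 3 Hardness Criteria

In Sections 3 and 4, $M\ne[0]$ is connected and $\text{Pl-GH}(M)$ is assumed **not** to be #P-hard. So the failure of any conclusion below implies hardness. Applying Theorem 3 to $\left(\begin{smallmatrix}0&|A|\\|A|^{\mathsf T}&0\end{smallmatrix}\right)$ gives the following.

> **(★)** If $A$ is available, each block of $|A|$ has entries $u_iv_jK_\rho(x_i,y_j)>0$, with all $\rho_r\neq1$. All $2^d$ fibers of $x$ carry the same multiset of values $u_i$, and likewise for $y$ and $v$.

The fibers are the classes of proportional rows of the block, and $u$ is proportional to its row sums. If $|A|$ is symmetric and the block is $X\times X$, Theorem 3 lets us take $y=x$ and $v=u$.

### 3.1 Removing Proportional Rows

By (★), $|B_{ij}|=\mu_i\mu_jK_\rho(x_i,y_j)$ with $\mu$ available. Hence $B'_{ij}=B_{ij}/(\mu_i\mu_j)$ is available. Its rows have equal norms, so proportional rows agree up to sign. The same holds for columns. Write $\bar i$ for the proportionality class of $i$. Then
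$$B_{ij}=\nu_i\nu_jN_{\bar i\bar j},\qquad\nu_i=\epsilon_i\mu_i,\quad\epsilon_i=\pm1,$$
where $N$ has no zero entries and no proportional rows or columns. If $R=C$, then $N$ is symmetric. *Switching* means negating $\epsilon$ on some classes.

From now on $R$ and $C$ denote the sets of classes. A matrix $A$ on classes is *even* if $(A_{\bar i\bar j})$ is available, and *odd* if $(\epsilon_i\epsilon_jA_{\bar i\bar j})$ is available. Even and odd vectors are defined in the same way. Thus $N$ is odd.

The top part of $B'B'^{\mathsf T}$ is a multiple of $\epsilon_i\epsilon_j[\bar i=\bar j]$, and similarly for columns. So $I$ is both odd and even. It follows that, for all real $t$, the vectors
$$\omega^+_t(c)=\sum_{i\in c}\mu_i^t\qquad\text{and}\qquad\omega^-_t(c)=\sum_{i\in c}\epsilon_i\mu_i^t\tag{1}$$
are even and odd, respectively.

The weight $1/\omega_0^+$ turns a sum over indices into a sum over classes. We may therefore build gadgets on classes, provided that every nonterminal vertex meets an even number of odd functions. The signs $\epsilon$ then cancel, except possibly at the terminals. In particular, $|A|$ is even for any such signature $A$. Both Lemma 1 and (★) hold on classes.

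### 3.2 Cube Criterion

**Lemma 8.** Consider all even matrices $A\ge0$ that have a given block $X\times Y$, and suppose there is one. There are maps $x:X\to\mathbb F_2^d$ and $y:Y\to\mathbb F_2^d$, each with fibers of equal size, such that every such $A$ equals $u_iv_jK_\sigma(x_i,y_j)$ on the block. Some $A$ has all $\sigma_r\ne1$. The coordinates that (★) gives for $A$ are the pairs $(x_r,y_r)$ with $\sigma_r\ne1$, up to order and complementation.

*Proof.* The entrywise logarithms of these blocks form a real vector space. After subtracting row and column means, each has the form $\sum_rc_rs_rs_r'^{\mathsf T}$, where $s_r=(-1)^{x_r}$ and $s'_r=(-1)^{y_r}$.

There are finitely many systems $(s_r,s'_r)_r$, and a real vector space is not a finite union of proper subspaces. So one system serves for all $A$. Discard each $r$ for which $c_r$ always vanishes. A generic $A$ then has all $c_r\ne0$.

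The column space of $\sum c_rs_rs_r'^{\mathsf T}$ is spanned by the $s_r$ with $c_r\neq0$. Its only $\pm1$-valued vectors are these $\pm s_r$. This gives the last assertion. ∎

A *cube* is a set $X=\mathbb F_2^d\times[m]$ such that some even matrix has the block $X\times X$ and equals $K_\rho\otimes J_m$ there, with $0<\rho_r<1$. A matrix *induces* $A$ on the cube if it equals $A\otimes J_m$ on $X$ and vanishes between $X$ and its complement.

**Lemma 9.** Let $A$ be induced on a cube by an even or odd matrix.

(a) If $A$ has no zero entry, then $|A|$ is a product kernel.

(b) If the inducing matrix is even and $\langle A,J\rangle\ne0$, then $A$ is a product kernel.

(c) If $|A|=K_\rho$ and $A$ has unit diagonal, then conjugation by a diagonal sign matrix turns $A$ into $\bigotimes_r\left(\begin{smallmatrix}1&\tau_r\rho_r\\\rho_r&1\end{smallmatrix}\right)$, with $\tau_r=\pm1$.

*Proof.* (a) By Lemma 8, each coordinate of $|A|\otimes J_m$ is either a coordinate of the cube or independent of all of them. It is constant on the fibers of the cube, so the first case holds. Thus $|A|_{xy}=u_xv_yK_\sigma(x,y)$. Applying (★) to $|A|\circ K_\rho^{\circ t}$ for large $t$ shows that $u$ and $v$ are constant.

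(b) After scaling, $K_\rho^kAK_\rho^k$ tends to a nonzero multiple of $J$. So for large $k$ it has constant sign, and by (a) it is a product kernel. The matrix $K_\rho^{-1}$ is also a product kernel.

(c) Write $A=\Sigma\circ K_\rho$ and $A_t=\Sigma\circ K_\rho^{\circ t}$. If $x,y$ have Hamming distance $k$, then
$$\lim_{t\to\infty}(A_t^2)_{xy}/K_\rho(x,y)^t=\sum_z\Sigma_{xz}\Sigma_{zy},$$
where $z$ runs over the $2^k$ points on shortest paths from $x$ to $y$. For $k\le1$ the sum has absolute value $2^k$. So for large $t$ the cube is a block of $A_t^2$, and by (★) this block has no zero entry. By (a), the sum has absolute value $2^k$ for every $k$. Hence $\Sigma_{xz}\Sigma_{zy}=\Sigma_{xy}$ for all these $z$.

Let $\gamma_r$ be the part of $\Sigma$ on the pairs $(x,x+e_r)$. We have shown that the $\gamma_r$ commute and that $A=\prod_r(I+\rho_r\gamma_r)$. The diagonal matrix $\gamma_r^2$ commutes with every $\gamma_s$, so it is a scalar $\tau_r$. The images of one standard basis vector under the products $\prod_r\gamma_r^{x_r}$ form the required signed basis. ∎

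**Corollary 10.** Let $N'$ be odd, with nonzero and pairwise nonproportional rows. Then $N'N'^{\mathsf T}$ is invertible, and its blocks are cubes with $m=1$. In particular, $N$ is square and invertible.

*Proof.* Scale $N'N'^{\mathsf T}$ to have unit diagonal. Its other entries then have absolute value less than 1. Apply (★) and Lemma 9(c) to each block. For the last assertion use both $N$ and $N^{\mathsf T}$. ∎

### 3.3 Field Criterion

**Lemma 11.** Let $W\ge0$ be even, with constant row sums on a block $X\times X$. If $g\ge0$ is an even vector, then $Wg$ is constant on $X$. In particular, $g$ is constant on every cube with $m=1$.

*Proof.* Proportional rows of the block are equal, so $f=Wg$ is constant on its fibers. On $X$ it is either zero or positive. In the second case apply (★) to $\operatorname{diag}(f)W$. For the last assertion, note that $K_\rho$ is invertible and has constant row sums. ∎

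The *Wheatstone gadget* is a 4-cycle of edges $U$, with a chord $F$ between its two nonterminal vertices. Its signature is
$$\mathcal W_U(F)_{jj'}=\sum_{i,i'}U_{ij}U_{ij'}\,F_{ii'}\,U_{i'j}U_{i'j'} .$$
It is even if $U$ is odd and $F$ is even. It is nonnegative if $F$ is positive semidefinite, and positive semidefinite if $F$ is nonnegative.

**Lemma 12.** (a) A positive even vector is constant on each side.

(b) Let $U$ be an odd orthogonal matrix and $g\ge0$ an even vector. If $P=U\operatorname{diag}(g)U^{\mathsf T}$ has positive diagonal, then $g$ is constant on its support.

*Proof.* We first show that the hypotheses of (b) imply
$$F_{ii'}:=P_{ii'}^2/(P_{ii}P_{i'i'})\in\{0,1\}.\tag{2}$$
The matrix $F$ is even and positive semidefinite, with unit diagonal. So $W_k=\mathcal W_U(F^{\circ k})$ is symmetric and nonnegative, with positive diagonal and row sums 1. By Lemma 11, $W_k$ replaces $g$ by its average on each block. Hence
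$$g^{\mathsf T}W_kg=\sum_{i,i'}P_{ii'}^2F_{ii'}^k$$
takes finitely many values as $k$ varies. If (2) failed, it would be strictly decreasing.

(a) Let $g>0$ be even on $C$, and take $U=(NN^{\mathsf T})^{-1/2}N$. Then $P$ is positive definite, so (2) makes it diagonal. By Corollary 10 and Lemma 11, its diagonal is constant on the blocks of $NN^{\mathsf T}$. So $P$ commutes with $NN^{\mathsf T}$, and therefore $PN=N\operatorname{diag}(g)$. As $N$ has no zero entry, $g$ is constant. The argument for $R$ is the same.

(b) By (a), the diagonal of $P$ and the row sums of $|P|$ are constant. By (2), $P$ is then a direct sum of rank-one blocks of equal size. So it has only one nonzero eigenvalue. ∎

## 4 Tensor Decomposition

In this section we show that $M$ has a product form (Theorem 16). We factor $N$ first and the vertex weights afterwards.

Apply Lemma 8 to $R\times C$, and let $h$ be the size of the fibers. By Lemma 12(a),
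$$\text{every positive even }R\times C\text{ matrix has the form }c\,K_\sigma(x_i,y_j).\tag{3}$$
After complementing coordinates of $y$ and taking an entrywise power, we have an even matrix $K_{ij}=K_\rho(x_i,y_j)$ with all $\rho_r>0$ as small as we wish. If $R=C$ we may take $y=x$, by applying the last sentence of Lemma 8 to $KK^{\mathsf T}$. Taking top parts shows that $[x_i=y_j]$, $[x_i=x_{i'}]$ and $[y_j=y_{j'}]$ are even.

Let $S=\operatorname{sgn}N$, and let $S_{xy}$ be its $h\times h$ submatrices on pairs of fibers. The odd matrices $N_t=S\circ K^{\circ t}$ have no proportional rows, so they are invertible. For $t>0$ their top part is $N_\infty=\bigoplus_xS_{xx}$.

**Lemma 13.** Every $S_{xx}$ is a Hadamard matrix.

*Proof.* The matrix $Q=(N_tN_t^{\mathsf T})\circ[x_i=x_{i'}]$ is odd and positive definite. It tends to $\bigoplus_x S_{xx}S_{xx}^{\mathsf T}$ as $t\to\infty$. So it suffices to prove that $Q$ is scalar for every $t$. Suppose it is not.

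For small $z>0$ the matrix $Q^zS$ has the signs of $S$. By (3) its entries are $c\,S_{ij}K_\sigma(x_i,y_j)$. Thus the columns of $S_{xy}$ are eigenvectors of $Q^z$ with eigenvalue $cK_\sigma(x,y)$. For fixed $x$ these columns span $\mathbb R^h$, so some $\sigma_r\ne1$. Eigenvectors with different eigenvalues are orthogonal. Hence the set
$$\Delta=\{r:\ S_{xy}^{\mathsf T}S_{x,y+e_r}=0\text{ for all }x,y\}$$
is nonempty.

Sum $\mathcal W_S([x_i=x_{i'}])$ over the fibers of $y$. The result induces $\sum_x\|S_{xy}^{\mathsf T}S_{xy'}\|^2$ on the cube $C$. By Lemma 9(b) this is a product kernel, so it vanishes exactly when $y_\Delta\ne y'_\Delta$. In particular, the relation $[y_\Delta=y'_\Delta]$ is even, and so are its analogues on $R\times C$ and $R\times R$.

By (3), for small $z$ the matrix $(N_1N_1^{\mathsf T})^zN_1$ has the form $S_{ij}f(x_i+y_j)$. This is a linear condition, so by analyticity it holds for all $z$. At $z=-1/2$ we get an odd orthogonal matrix $U$ of this form.

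Let $p_\xi$ and $p'_\eta$ be the coordinate projections onto $\{x_\Delta=\xi\}$ and $\{y_\Delta=\eta\}$. The vanishing just proved shows that $\tilde p_\xi=U^{\mathsf T}p_\xi U$ commutes with $p'_\eta$. Take a 4-cycle of edges $U$, and join each of its vertices to a terminal by equality of the $\Delta$-coordinates. The signature is
$$\operatorname{tr}(\tilde p_\xi p'_\eta\tilde p_{\xi'}p'_{\eta'})=[\xi=\xi'][\eta=\eta']\,\theta(\xi,\eta),\qquad\theta(\xi,\eta)=\|p_\xi Up'_\eta\|^2 .$$

We claim that $\theta>0$. Fix $x$ with $x_\Delta=\xi$. The columns of $U$, restricted to the fiber of $x$, span $\mathbb R^h$. If $\theta(\xi,\eta)=0$, they are all orthogonal to the columns of $S_{xy}$ with $y_\Delta=\eta$, which is impossible.

The function $\theta$ is even, being obtained from $U\circ U$ by summing over fibers. An edge $1/\theta$ between adjacent terminals cancels it and leaves a crossover on $\mathbb F_2^\Delta$. Summing $K$ over the other coordinates gives a kernel $K_{\rho_\Delta}$ there. This contradicts Lemma 4. ∎

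**Lemma 14.** After switching and relabeling, $N=c\,\bigotimes_rT_r\otimes H$, with $c>0$, $H$ Hadamard, and $T_r$ as in Definition 6. If $R=C$, the switching and the labels are the same for rows and columns.

*Proof.* Let $A=N_1N_\infty^{\mathsf T}/h$. Its submatrix $A_{xx}$ is $I$, and each row of $A_{xx'}$ has norm $K_\rho(x,x')$. By (★) the blocks of $A$ have no zero entries. Since the diagonal is nonzero, each block has the form $X\times X$. Such an $X$ meets every fiber exactly once. We can therefore label $R$ by $\mathbb F_2^d\times[h]$ so that $|A|=K_\rho\otimes I_h$.

By Lemma 9(c), after switching we have $A=\prod_r(I+\rho_r\gamma_r)$. On the cube $\mathbb F_2^d\times\{a\}$, the matrix $\gamma_r$ acts on coordinate $r$ as $\left(\begin{smallmatrix}0&\tau_r(a)\\1&0\end{smallmatrix}\right)$. Treat $A'=N_1^{\mathsf T}N_\infty/h$ in the same way, to get $\gamma'_r$ and $\tau'_r(b)$. If $R=C$, then $A'=A$ and we make the same choices.

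From $AN_\infty=N_1=N_\infty A'^{\mathsf T}$ we get $\gamma_rN_\infty=N_\infty\gamma_r'^{\mathsf T}$. Applying this twice gives $\tau_r(a)=\tau'_r(b)$ for all $a,b$, because $S_{xx}$ has no zero entry. Call this common sign $\tau_r$. The same relation now says $S_{x+e_r,x+e_r}=\tau_rS_{xx}$. With $H=S_{00}$ we obtain
$$S=\prod_r(I+\gamma_r)\,N_\infty=\bigotimes_r\begin{pmatrix}1&1\\1&\tau_r\end{pmatrix}\otimes H .$$
Finally, $|N|$ is given by (3). ∎

**Lemma 15.** Let $f\ne0$ be an odd vector on one side. Then all $\tau_r=1$, and $f(x,a)=c\,\chi(x)\,o_a$ with $\chi$ a character and $o_a\in\{0,\pm1\}$.

*Proof.* Say the side is $R$. By Lemma 11, $f(x,a)^2$ does not depend on $x$. By Lemma 12(b) with $U=N_\infty^{\mathsf T}/\sqrt h$, we may scale $f$ to have values in $\{0,\pm1\}$.

With $A$ as in Lemma 14, the matrix $E=\operatorname{diag}(f)A\operatorname{diag}(f)$ is even. Consider a cube $\mathbb F_2^d\times\{a\}$ in the support of $f$. As the $\rho_r$ are small, the entries of $E$ on it have positive sum. So $E$ induces a product kernel there. Product kernels are symmetric, which gives $\tau_r=1$. It also follows that $f(\cdot,a)=\pm\chi_a$ for a character $\chi_a$.

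The row sums of $E$ on this cube are $\prod_r(1+\chi_a(e_r)\rho_r)$. By Lemma 12(b) they are the same for all $a$ in the support.

Summing $E$ over $a$ and using Lemma 9(b) shows that $\sum_a\chi_a(x+x')$ is a product kernel. Thus, for $a$ uniform in the support, the signs $\chi_a(e_r)$ are independent random variables. If one of them were nonconstant, two of the $\chi_a$ would differ in exactly that sign. Their row sums would then differ. Hence all $\chi_a$ coincide. ∎

**Theorem 16.** $M$ has a product form, and evaluating its core on planar graphs reduces to $\text{Pl-GH}(M)$.

*Proof.* Lemma 14 gives condition 1 of Definition 6, after absorbing $c$ into $\nu$. The sums in condition 2 are the vectors (1) at $t=k$. The even ones are constant by Lemma 12(a).

On a given side, consider those functions $t\mapsto\omega_t^-(x,a)$ that are not identically zero. On an interval where none of them vanishes, they agree up to sign by Lemma 15. By analyticity they agree up to fixed signs everywhere. So all $\omega^-_t$ are multiples of one odd vector $\chi\otimes o$. If they all vanish, take $o=0$ on that side. This gives conditions 2 and 3.

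To evaluate the core on a connected graph, put $N_\infty$ on the edges and $\chi\otimes o$ on the vertices of odd degree. Then use Lemma 2 to restrict one vertex to the fiber $x=0$. ∎

## 5 Hadamard Cores

In this section we show that flatness separates the hard cores from the others, and we prove Theorem 7.

### 5.1 Cores That Are Not Flat

**Theorem 17.** If $(H,o)$ is not flat, then computing $Z_{H,o}$ on planar graphs is #P-hard.

Suppose otherwise. Replace every index $a$ by two signed copies whose signs add up to $2o_a$. This turns the core problem into a problem $\text{Pl-GH}(M)$, up to a factor $2^{|V|}$ and the choice of sides. So Section 3 applies, with $N=H$ and with $o$ odd. By Lemma 12(b), every nonnegative even vector on a side is constant on its support. Write $\mathcal W=\mathcal W_H$; its adjoint is $\mathcal W^*=\mathcal W_{H^{\mathsf T}}$.

Draw an edge gadget in a disk, with its terminals on the boundary, and consider its medial curves. Each edge becomes a crossing, and the regions alternate between vertices and faces. There are two open curves, called *strands*, with two ends next to each terminal. Call the gadget *returning* if each strand has both ends at the same terminal. Otherwise the ends are paired in a *parallel* or a *crossed* way.

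**Lemma 18.** Some returning gadget of the core has a signature $A$ that is even, nonnegative and positive semidefinite, has positive diagonal, and has $\langle A,J\rangle/\operatorname{tr}A\notin\mathbb Z$.

*Proof.* Let $A_0$ be a signature that violates flatness. For every $t$, the nonzero row sums of $|A_0|^{\circ t}$ are equal, and so are the nonzero column sums. So all nonzero rows of $|A_0|$ have the same multiset of entries. In (★), each block then has constant $u,v$ and has $d\ge1$.

It follows that $A_1=A_0^{\circ2}(A_0^{\circ2})^{\mathsf T}$ has an entry strictly between 0 and the common value of its nonzero diagonal entries. So the ratio $\varrho$ of entry sum to trace for $A_1^{\circ k}$ is strictly decreasing in $k$. It lies in $[1,h]$.

The gadget for $A_1$ is a gadget in series with its mirror image, so it is not crossed. Neither is the gadget for $A_1^{\circ k}$. The Wheatstone construction exchanges the parallel and returning types. It also replaces $\varrho$ by $h/\varrho$ and makes the diagonal positive. Apply it once or twice, and choose $k$ so that the ratio is not an integer. ∎

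We may assume that $A$ is indexed by rows. Let $Y_{jk}$ be the entrywise product of columns $j$ and $k$ of $H$. The *Nomura algebra* $\mathcal N$ consists of the matrices $F$ for which every $Y_{jk}$ is an eigenvector. We write $FY_{jk}=\Psi(F)_{jk}Y_{jk}$. Define $\mathcal N'$ and $\Psi'$ from $H^{\mathsf T}$ in the same way. We recall the facts we need from [JMN], with short proofs.

For fixed $j$, the vectors $Y_{jk}/\sqrt h$ form an orthonormal basis that contains a multiple of $\mathbf 1$. So the members of $\mathcal N$ are symmetric, commute, and have constant row sums.

Since $\mathcal W(F)_{jk}=Y_{jk}^{\mathsf T}FY_{jk}$, we have $\|\mathcal WF\|^2\le h^3\|F\|^2$, with equality exactly on $\mathcal N$. Thus $\mathcal N$ is the top eigenspace of $\mathcal W^*\mathcal W$, and $\Psi'=\mathcal W^*/h$ maps $\mathcal N'$ onto $\mathcal N$. The map $\Psi'$ turns products into entrywise products. Hence $\mathcal N$ is closed under both products, and it contains $I$ and $J$.

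Let $\mathcal P=\lim_k(h^{-3}\mathcal W^*\mathcal W)^k$ be the orthogonal projection onto $\mathcal N$. It preserves trace and entry sum, and it commutes with both kinds of multiplication by members of $\mathcal N$. By Lemma 1 it preserves evenness.

**Lemma 19.** The rows can be partitioned into cubes with common parameters $d\ge1$ and $m$ so that the following holds. Let $F_{s,t}$ induce $\left(\begin{smallmatrix}s&t\\t&s\end{smallmatrix}\right)^{\otimes d}$ on each cube. Put $\pi=F_{1,0}/m$, $\beta=F_{1,1}$ and $\bar E=\pi(E\circ\beta)\pi$.

(a) For $s>0$ and $t\ge0$, the matrix $F_{s,t}$ is even and lies in $\mathcal N$.

(b) If $E$ is even and $\langle E,\beta\rangle\ne0$, then $\mathcal P\bar E=cF_{s,t}$ for some reals $c,s,t$.

(c) $\bar A=cF_{1,\rho}$ for some $c>0$ and $0<\rho<1$.

*Proof.* The matrix $\mathcal PA$ is nonnegative and positive semidefinite, with constant diagonal. Scale $A$ so that this diagonal is 1. The row sums of $\mathcal PA$ are then not integers. By (★), its blocks are cubes of positive dimension.

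Let $\alpha$ be the top part of $\mathcal PA$. Among the even equivalence relations in $\mathcal N$ that strictly contain $\alpha$ and lie in the support of $\mathcal PA$, choose a minimal one $\beta$. The blocks of $F=\mathcal PA\circ\beta$ are cubes whose fibers are the classes of $\alpha$. They share $d$ and $m$, because $\alpha$ and $\beta$ have constant row sums.

*Claim.* Suppose that an even $E\in\mathcal N$ induces some $K_\sigma$ with $0<\sigma_r<1$ on each cube. Then all these parameters are equal.

Work on the classes of $\alpha$. Consider the even members of $\mathcal N$ that induce positive definite matrices on all the cubes. They commute and are closed under products and real powers. So their matrix logarithms form a linear space, which is closed.

Let $\sigma$ be the largest parameter of $E$, and let $\Lambda$ be the adjacency matrix of the cube edges with that parameter. As $t\to\infty$, $\log(E^{\circ t})=\sigma^t(\Lambda+o(1))$. So $e^\Lambda$ is induced by an even member of $\mathcal N$. Its support is an equivalence relation, which equals $\beta$ by minimality. This proves the claim.

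(a) The claim gives $F=F_{1,\rho}$. Take entrywise powers and the top part.

(b) The matrix $E'=\mathcal P\bar E$ has constant nonzero row sums. So for large $k$ and then large $l$, Lemma 9(b) shows that a multiple of $(F^kE'F^k)\circ F^{\circ l}$ satisfies the hypothesis of the claim. Undo the two operations.

(c) On each cube, $\bar A$ induces some $cK_\sigma$ with $c>0$ and $\sigma_r\ge0$, by Lemma 9(b). For $t>0$, the row sums of $\bar A\circ F_{1,t}$ are constant by Lemma 12(a). So they equal the row sums of its projection $F\circ F_{1,t}$. This says $c\prod_r(1+t\sigma_r)=(1+t\rho)^d$ for all $t>0$. Hence $c=1$ and all $\sigma_r=\rho$. ∎

The next lemma carries an extra wire through the gadget for $A$.

**Lemma 20.** There is a gadget of the core with terminals $a,b,c,b'$ in this cyclic order, all of even degree, with the following properties. View its signature as a family of matrices $\Phi_{ac}$ with indices $b,b'$.

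(a) For $F\in\mathcal N$, the matrix $\Phi_{ac}$ commutes with $F$ and with $\operatorname{diag}(F_{a,\cdot})$.

(b) $\Phi_{ac}\mathbf 1=\kappa A_{ac}\mathbf 1$ for a constant $\kappa>0$.

*Proof.* Let $a,c$ be the terminals of the gadget for $A$. Replace the strand that returns to $a$ by three parallel copies, and extend the checkerboard shading. An edge that the strand traverses once becomes a path of length three. An edge that it traverses twice becomes a $3\times3$ array of crossings. Old vertices keep their degrees, and a bipartition extends to the new graph.

The three copies bound two narrow channels, whose cells are alternately vertices and faces. The outer channel starts at a new terminal $b$ and ends at a new terminal $b'$. The inner channel starts in the face between $a$ and $b$, and ends in the face between $a$ and $b'$. Every other vertex cell has degree four and carries no weight.

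(a) Suppose a row vertex in a channel has neighbors $j,k$ before it and $j',k'$ after it. Summing over it gives $Y_{jk}^{\mathsf T}Y_{j'k'}$, and
$$\Psi(F)_{jk}\,Y_{jk}^{\mathsf T}Y_{j'k'}=Y_{jk}^{\mathsf T}FY_{j'k'}=Y_{jk}^{\mathsf T}Y_{j'k'}\,\Psi(F)_{j'k'} .$$
So an edge $\Psi(F)$ drawn across a face cell can be moved to the next face cell. Applying $F$ at $b$ creates such an edge. Moving it along the outer channel turns it into $F$ applied at $b'$.

Similarly, write $F=\Psi'(F')$. An edge $F$ between $a$ and $b$ then moves along the inner channel, and becomes an edge between $a$ and $b'$.

(b) Summing over $b'$ joins two of the three copies into a finger, which we retract one crossing curve at a time. If its tip is a vertex, that vertex has degree two. By orthogonality we may delete it and identify its neighbors, gaining a factor $h$. If its tip is a face, that face is a pair of parallel edges, which cancel because $H_{ij}^2=1$. At the end we have the original gadget and an isolated terminal $b$. ∎

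Multiply $\Phi$ by $\beta_{ab}\beta_{bc}$, apply $\pi$ at all four terminals, and rescale. This gives a function $\bar\Phi$ on the classes of $\alpha$. It vanishes unless all four arguments lie in one cube. There, by Lemma 19(c),
$$\bar\Phi_{ac}\mathbf 1=F_{1,\rho}(a,c)\,\mathbf 1 .\tag{4}$$
In the coordinates $b+a$ and $b'+a$, the matrix $\bar\Phi_{ac}$ commutes with $D^{\otimes d}$ for every positive diagonal $2\times2$ matrix $D$.

These facts need not determine $\bar\Phi$. We show that they determine the value of every closed network.

**Lemma 21.** Let $\Gamma$ be a connected network of boxes $\bar\Phi$ and edges $F_{s,t}$ with $s,t>0$. Its value, summed over the classes of $\alpha$, is $n\,z(\Gamma)^d$. Here $n$ is the number of cubes, and $z(\Gamma)$ is the value of the Boolean network with edges $\left(\begin{smallmatrix}s&t\\t&s\end{smallmatrix}\right)$ and boxes $\rho^{[a\ne c]}[b=b']$.

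*Proof.* We use induction on the number of boxes. With no box the statement is clear.

Otherwise choose one box. Replace $\bar\Phi_{ac}$ by $\bar\Phi_{ac}g^{\otimes d}$ in the coordinates above, where $g$ is a $2\times2$ matrix. The value becomes a form $p(g)$ of degree $d$, and the Boolean value becomes a linear form $\ell(g)$. It suffices to show that $p=n\ell^d$.

Every entrywise positive $g$ can be written as $D_1\left(\begin{smallmatrix}s&t\\t&s\end{smallmatrix}\right)D_2$ with positive diagonal $D_1,D_2$. So it is realized by an edge to $a$, an edge in series, and another edge to $a$.

Suppose that such a $g$ has rank one, so that $s=t$. By (4), $\bar\Phi_{ac}g^{\otimes d}=F_{1,\rho}(a,c)\,g^{\otimes d}$. We may therefore remove the box, delete the series edge (which is constant on cubes), and draw an edge $F_{1,\rho}$ from $a$ to $c$ through the gap. The same change is valid in the Boolean network. By induction,
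$$p(g)=n\,\ell(g)^d>0\qquad\text{for all positive }g\text{ of rank one.}\tag{5}$$

Next take positive $g_1,g_2$ with $p(g_1g_2)\ne0$. In the network for $g_1\operatorname{diag}(s,t)g_2$, the middle factor is a single edge $F_{s,t}$. The rest is an edge gadget with an even signature $E$, and $\langle E,\beta\rangle$ is a positive multiple of $p(g_1g_2)$. The value is proportional to $\langle E,F_{s,t}\rangle=\langle\mathcal P\bar E,F_{s,t}\rangle$. By Lemma 19(b), this is a multiple of the $d$-th power of a linear form in $s,t$.

The planes $\{g_1\operatorname{diag}(s,t)g_2\}$ are Zariski dense among the two-dimensional spaces of $2\times2$ matrices, since a generic such space is spanned by two matrices of rank one. So a generic projective line meets the hypersurface $p=0$ in one point. Hence $p=c\,\ell'^d$ for a linear form $\ell'$.

By (5), $\ell'/\ell$ is constant on the connected set of positive rank-one matrices. These matrices span the whole space, so $p=n\ell^d$. ∎

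*Proof of Theorem 17.* By Lemma 21 we can evaluate networks over $\mathbb F_2^d$ with edges $K=\left(\begin{smallmatrix}1&\rho\\\rho&1\end{smallmatrix}\right)^{\otimes d}$ and boxes $K(a,c)[b=b']$. A chain of $k$ boxes that share $a$ and $c$ has signature $K(a,c)^k[b=b']$. Lemma 1 extracts the crossover $[a=c][b=b']$. This contradicts Lemma 4. ∎

### 5.2 Flat Cores

**Lemma 22.** Let $(H,o)$ be flat. For planar $G$, the integer $Z_{H,o}(G)$ is zero or has no prime factor larger than $h^2$. Consequently, it can be computed in $\mathrm{FP}^{\mathrm{LWPP}}$.

*Proof.* We choose the vertices in the order $v_n,v_{n-1},\dots,v_1$. Let $G_k$ be $G$ without the edges that have both ends among $v_{k+1},\dots,v_n$. Take for $v_k$ an unchosen vertex on the outer face of $G_k$. One exists, because every edge of $G_k$ has an unchosen end. Deleting edges only enlarges the outer face, so $v_k,\dots,v_n$ all lie on it.

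Glue $G_k$ to its mirror image along $v_{k+1},\dots,v_n$, and let $s_k$ be the value of the resulting graph. Then $s_0=h^n$ and $s_n=Z_{H,o}(G)^2$.

With the two copies of $v_k$ as terminals, this graph is a planar edge gadget. Its signature $P$ is a Gram matrix. We have $s_k=f^{\mathsf T}Pf$, where $f$ is $o$ or $\mathbf 1$ according to the parity of $\deg v_k$. Also $s_{k-1}=\operatorname{tr}P$, since doubled edges cancel.

By flatness, $P$ is a multiple of a matrix with entries $0,\pm1$. So if $s_k\ne0$, then $s_{k-1}\ne0$, and $s_k/s_{k-1}$ is a ratio of positive integers that are at most $h^2$. This proves the first assertion.

Let $V_n$ consist of 0 and the integers of absolute value at most $h^n$ with no prime factor above $h^2$. It can be listed in time $\mathrm{poly}(n)$. For an input $(G,v)$ of length $n$, with $G$ planar and $v\in V_n$, consider
$$\prod_{\substack{u,u'\in V_n\\u\ne u'}}(u-u')\ \cdot\prod_{u\in V_n\setminus\{v\}}\frac{Z_{H,o}(G)-u}{v-u}.$$
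Use the value 0 on other inputs. The denominators divide the first product, and GapP is closed under uniform products of polynomial length [FFK]. So this is a GapP function. It equals the first product if $Z_{H,o}(G)=v$, and 0 otherwise. Hence the test $Z_{H,o}(G)=v$ is in LWPP, and we can try all candidates $v$. ∎

*Proof of Theorem 7.* Part (a) follows from Lemma 2 and Theorems 16 and 17.

For (b), we may assume that $G$ and $M$ are connected and that sides are assigned to the vertices. Definition 6 gives the value
$$\prod_vw_{\deg v}\cdot Z_{H,o}(G)\cdot\prod_rz_r(G),$$
where $z_r$ is the Boolean partition function of $T_r$, with an extra factor $(-1)^{x_v}$ at certain vertices of odd degree.

If $\tau_r=-1$, condition 3 lets us assume that all degrees are even. With $\mathrm i=\sqrt{-1}$, write $T_r(x,y)=\mathrm i^x\,\mathrm i^y\,(-\mathrm i\sigma_r)^{[x\ne y]}$. The factors $\mathrm i^{x_v\deg v}$ are then signs.

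So in both cases $z_r$ is a zero-field Ising sum, with the factor $(-1)^{x_v}$ on some vertex set $X$. It vanishes if $|X|$ is odd. Otherwise choose an edge set that has odd degree exactly on $X$, and absorb the signs by negating the off-diagonal weights on those edges. The FKT algorithm evaluates the result [Kas]. Lemma 22 handles the core.

If a function in $\mathrm{FP}^L$ with $L\in\mathrm{LWPP}$ is #P-hard, then $\mathrm{PP}^{\mathrm{PP}}\subseteq\mathrm{PP}^L=\mathrm{PP}$. ∎

## 6 Polynomial-Time Cases

In this section we give polynomial-time algorithms for two families of cores.

### 6.1 Sylvester Cores

Call a matrix without zeros *Sylvester* if, in its sign matrix, the entrywise product of any three rows is a row up to sign.

Switch a Sylvester Hadamard matrix so that its first row and column are constant, and multiply $o$ by the same signs. Up to a global sign, its rows then form a group and its columns are the characters of that group. So $H_{xy}=\pm(-1)^{x\cdot y}$ for a nondegenerate bilinear form on $\mathbb F_2^k$. In the symmetric case, rows and columns get the same labels.

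Call a function on $\mathbb F_2^k$ *quadratic* if it equals $c\,[x\in X](-1)^{Q(x)}$, where $c$ is real, $X$ is a coset, and $\deg Q\le2$.

**Lemma 23.** A Sylvester core, normalized in this way, is flat if and only if $o$ is quadratic on each side. In that case $Z_{H,o}$ is computable in polynomial time on all graphs.

*Proof.* Quadratic functions are closed under products and under summing out a variable. Indeed, a variable that occurs in a linear constraint can be substituted, and otherwise $\sum_x(-1)^{xL+Q}=2[L=0](-1)^Q$. If $o$ is quadratic, this gives both flatness and the algorithm.

Conversely, let the core be flat, and suppose $o\ne0$ on the rows. A pendant vertex has signature $f=H^{\mathsf T}o$. So $|f|$ is constant on its support $X$, and we scale it to be 1 there. A row vertex of degree three gives $\pm f(y_1+y_2+y_3)$.

Place three such vertices and one pendant vertex around a central vertex $z$. This gives a planar gadget with terminals $y,y',y''$ and signature proportional to
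$$\sum_zf(z)\,f(z+y+y')\,f(z+y+y'')\,f(z+y'+y'').$$
Glue it to its mirror image along the terminals, and sum over $y''$. Put $a=y+y'$ and $f_a(z)=f(z)f(z+a)$. The resulting edge gadget has signature proportional to
$$\sum_b\Big(\sum_zf_a(z)f_a(z+b)\Big)^2 .$$

Each term is at most its value at $a=0$. For $a\in X+X$ the term $b=0$ is positive, so flatness forces equality in every term. The term $b=0$ gives $X+a=X$, so $X$ is a coset. The other terms say that all second differences of the sign of $f$ are constant on $X$. So $f$ is quadratic, and hence so is its Fourier transform $o$. Columns are treated in the same way. ∎

**Theorem 24.** Let $M$ be real symmetric. Suppose that every nonzero component satisfies at least one of the following:

1. its matrix $B$ has a zero entry or is Sylvester;
2. the rank of $B$ is at most 11, or is not divisible by 4;
3. it is positive semidefinite.

Then $\text{Pl-GH}(M)$ is computable in polynomial time if every nonzero component has a product form with $H$ Sylvester and $o$ quadratic. Otherwise it is #P-hard.

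*Proof.* By Theorem 7 and Lemma 23, it suffices to show that $H$ is Sylvester in any product form.

In case 1, a product form excludes zeros. The Sylvester property passes from $B$ to $H$ by restricting to the labels with $x=0$.

In case 2, $\operatorname{rank}B=2^dh$. A Hadamard matrix has order 1, 2 or a multiple of 4, so $h\le8$. For these orders it is unique up to permuting and negating rows and columns, so it is Sylvester.

In case 3, $H$ is positive semidefinite. So $H=\sqrt h\,I$, and $h=1$. ∎

Case 1 contains all nonnegative matrices. It also contains all tensor products of real symmetric $2\times2$ matrices, because its condition holds for matrices with at most two rows and is preserved by tensor products.

**Corollary 25.** Let $M$ be real symmetric, connected, nonbipartite and of odd order. Then $\text{Pl-GH}(M)$ is #P-hard unless $M$ has rank one. A real symmetric circulant of odd order is #P-hard unless all its components have rank at most one. The exceptional cases are computable in polynomial time.

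*Proof.* Condition 2 of Definition 6 with $k=0$ shows that $2^dh$ divides the order. So $d=0$ and $h=1$. The nonzero components of a circulant of odd order are regular and of odd order, so they are not bipartite. ∎

### 6.2 Planar Tractability Beyond FKT

For a Hadamard matrix $H$, let $M_H$ be the bipartite matrix of order $4h$ with $B=H\otimes\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$. The algorithm below does not depend on the choice of $H$. This reflects the quantum isomorphism of Hadamard matrices of equal order, found by Chan and Martin [ChM] and by Gromada [Gro].

**Theorem 26.** $\text{Pl-GH}(M_H)$ is computable in polynomial time for every Hadamard matrix $H$. If $H$ is not Sylvester, then $\mathrm{GH}(M_H)$ is #P-hard.

*Proof.* The value is zero unless $G$ is bipartite with all degrees even. In that case each assignment of sides contributes $2^{|V|}Z_{H,0}(G)$. We use three rules.

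- Delete a pair of parallel edges.
- Delete an isolated vertex, gaining a factor $h$.
- Delete a vertex of degree two and identify its two distinct neighbors, gaining a factor $h$.

These rules keep the graph planar and bipartite, with even degrees. A nonempty simple planar bipartite graph has a vertex of degree at most three, so some rule always applies.

For general graphs, take the gadget $K_{4,4}$ with two terminals on one side. With the terminals on the rows, its signature is
$$A_{aa'}=\sum_{b,b'}\Big(\sum_jH_{aj}H_{a'j}H_{bj}H_{b'j}\Big)^4 .$$
For fixed $b$, the squares of the inner sums add up to $h^2$. So $0<A_{aa'}\le h^5=A_{aa}$. Equality holds exactly when, for every $b$, the product of rows $a,a',b$ is a row up to sign. If $H$ is not Sylvester, $A$ therefore has rank at least two.

Substituting the gadget for every edge reduces $\mathrm{GH}(A\oplus A')$ to $\mathrm{GH}(M_H)$, where $A'$ comes from $H^{\mathsf T}$. A nonnegative symmetric matrix with a block of rank at least two is #P-hard on general graphs [BG]. ∎

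Take $H$ of order 12. It is not Sylvester, so $M_H$ has order 48, is hard on general graphs, and is tractable on planar graphs. Its block $B$ has rank 12.

On the tractable side of the real dichotomy [GGJT], every block has rank a power of two. The same holds for $2\times2$ matrices, and it is preserved by direct sums and tensor products. So $M_H$ cannot be assembled from Boolean matchgates and real matrices that are tractable on all graphs. The description of planar tractability in [LM, CT] therefore does not extend to mixed signs.

## References

- [BG] A. Bulatov and M. Grohe. The complexity of partition functions. *Theoret. Comput. Sci.* 348, 2005.
- [CCL] J.-Y. Cai, X. Chen and P. Lu. Graph homomorphisms with complex values: a dichotomy theorem. *SIAM J. Comput.* 42, 2013.
- [CF] J.-Y. Cai and Z. Fu. Holographic algorithm with matchgates is universal for planar #CSP over Boolean domain. *SIAM J. Comput.* 51, 2022.
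- [CFGW] J.-Y. Cai, Z. Fu, H. Guo and T. Williams. A Holant dichotomy: is the FKT algorithm universal? *FOCS*, 2015.
- [ChM] A. Chan and W. J. Martin. Quantum isomorphism of graphs from association schemes. arXiv:2209.04581.
- [CM23] J.-Y. Cai and A. Maran. The complexity of counting planar graph homomorphisms of domain size 3. *STOC*, 2023.
- [CM24] J.-Y. Cai and A. Maran. Polynomial and analytic methods for classifying complexity of planar graph homomorphisms. arXiv:2412.17122.
- [CMT] J.-Y. Cai, A. Maran and Z. Tang. Spectral methods for the complexity of planar graph homomorphisms. arXiv:2609.36072.
- [CMY] J.-Y. Cai, A. Maran and B. Young. Planar graph homomorphisms: a dichotomy and a barrier from quantum groups. arXiv:2601.23198.
- [CT] J.-Y. Cai and Z. Tang. Entrywise logarithmic matrix algebra and dichotomy of planar graph homomorphisms. arXiv:2610.00828.
- [FFK] S. Fenner, L. Fortnow and S. Kurtz. Gap-definable counting classes. *J. Comput. Syst. Sci.* 48, 1994.
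- [GGJT] L. A. Goldberg, M. Grohe, M. Jerrum and M. Thurley. A complexity dichotomy for partition functions with mixed signs. *SIAM J. Comput.* 39, 2010.
- [Gro] D. Gromada. Quantum symmetries of Hadamard matrices. *Trans. Amer. Math. Soc.* 377, 2024.
- [JMN] F. Jaeger, M. Matsumoto and K. Nomura. Bose–Mesner algebras related to type II matrices and spin models. *J. Algebraic Combin.* 8, 1998.
- [Kas] P. W. Kasteleyn. Graph theory and crystal physics. In *Graph Theory and Theoretical Physics*, Academic Press, 1967.
- [LM] C. Liu and B. Meng. A dichotomy for planar graph homomorphisms with nonnegative weights. arXiv:2610.05412.
- [Und] Tractability of planar counting problems is undecidable on small domains. arXiv:2612.20631.
- [Val] L. G. Valiant. Holographic algorithms. *SIAM J. Comput.* 37, 2008.
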